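\documentclass{amsproc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\dH{\dim_{{\mathcal H}}}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cL{\mathcal L}
\def\cG{\mathcal G}
\def\Tr{\operatorname{Tr}}

\begin{document}

\title{Pinned distances, collinear triples and Cartesian products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the pinned Falconer conjecture for Cartesian products in every dimension $d\ge3$. If the dimensions of $A_1,\dots,A_d\subset\R$ add up to $s>\frac d2$, then the distances from a single point of $E=A_1\times\dots\times A_d$ fill a set of positive Lebesgue measure. Below the threshold we obtain the sharp dimension bound $\frac{2s}{d}$. We also show that $AA+AA+AA$ has positive measure whenever $\dH A>\frac12$, which is sharp as well. All of this follows from an optimal sixth moment estimate for the Fourier transform acting between two fractal measures, which we prove by counting collinear triples.
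\end{abstract}

\maketitle

\section{Introduction}

For a compact set $E\subset\R^d$, $d\ge2$, and a point $a$, let
$$\Delta(E)=\{|x-y|:x,y\in E\},\qquad \Delta_a(E)=\{|x-a|:x\in E\}.$$
Falconer's conjecture (\cite{Fal85}), that $\Delta(E)$ has positive Lebesgue measure when $\dH E>\frac d2$, was recently proved in \cite{OAI}; see also \cite{ILLLR,BIY}. The pinned conjecture asserts more: under the same hypothesis, $\Delta_a(E)$ has positive measure for some $a\in E$.

For the pinned problem the best thresholds in the literature are $\frac54$ in the plane, due to Guth, Iosevich, Ou and Wang (\cite{GIOW}), and $\frac d2+\frac14-\frac1{8d+4}$ for $d\ge3$, due to Du, Ou, Ren and Zhang (\cite{DORZ}). Liu settled the case of planar sets with equal Hausdorff and packing dimension (see \cite{GLW}).

Cartesian products are a basic test case, because the examples that force the exponent $\frac d2$ are products. Iosevich and Liu (\cite{IL}) used the Mattila integral (\cite{Mat87}) to obtain the unpinned threshold $\frac{d^2}{2d-1}$ for such sets. We work with a pinned integral of the same kind (compare \cite{Liu19}). With $e(w)=e^{2\pi iw}$, it is
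\begin{equation}\label{pinint}
\int\!\!\int_{\R}\left|\int e(-\xi|x-a|^2)\,d\mu(x)\right|^2d\xi\,d\mu(a).
\end{equation}
We show that for product measures in dimensions $d\ge3$ it converges in the entire conjectured range.

\begin{theorem}\label{dist}
Let $d\ge3$ and $E=A_1\times\dots\times A_d$, where $A_j\subset\R$ is compact and $\mathcal H^{s_j}(A_j)>0$. Order the factors so that $s_1\ge\dots\ge s_d$, and let $s=s_1+\dots+s_d$. There is a point $a\in E$ with the following properties.
\begin{itemize}
\item[(i)] If $s_1+s_2+s_3>\frac32$, in particular if $s>\frac d2$, then $\Delta_a(E)$ has positive Lebesgue measure.
\item[(ii)] In all cases, $\dH\Delta_a(E)\ge\min\{1,\frac23(s_1+s_2+s_3)\}\ge\min\{1,\frac{2s}d\}$.
\item[(iii)] If $d\ge6$ and $s>\frac d2$, then $\Delta_a(E)$ contains an interval.
\end{itemize}
\end{theorem}

The essential case is $d=3$, where the pinned threshold drops to $\frac32$. The other dimensions follow from it.

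The same proof applies to sums of products. Erdo\u gan, Hart and Iosevich (\cite{EHI}) showed that $a_1A+\dots+a_kA$ has positive measure for suitable $a_j\in A$ if $\dH A>\frac k{2k-1}$, which tends to $\frac12$ as $k\to\infty$. In fact three summands already reach $\frac12$.

\begin{theorem}\label{sumprod}
Let $A\subset\R$ be compact with $\mathcal H^\alpha(A)>0$. There are $a_1,\dots,a_6\in A$ such that
$$\dH(a_1A+a_2A+a_3A)\ge\min\{1,2\alpha\}$$
and, if $\alpha>\frac12$, the set $a_1A+a_2A+a_3A$ has positive measure and $a_1A+\dots+a_6A$ contains an interval. Moreover, if $\alpha>\frac12$, then $(A-A)(A-A)+(A-A)(A-A)$ is a neighborhood of $0$.
\end{theorem}

The exponents $\frac d2$, $\frac{2s}d$, $\frac12$ and $2\alpha$ cannot be improved. Indeed, for $0<\alpha<1$ and a rapidly increasing sequence of integers $q_i$, Falconer's set
$$A=\bigcap_i\{x\in[0,1]:\operatorname{dist}(x,q_i^{-1}\Z)\le q_i^{-1/\alpha}\}$$
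has dimension $\alpha$. The values on $A^k$ of any integral quadratic form lie within $O(q_i^{-1/\alpha})$ of $q_i^{-2}\Z$, so they form a set of dimension at most $2\alpha$.

Both theorems come from one estimate. Call a Borel measure $\mu$ on $\R$ \emph{$s$-Frostman} if $\mu(I)\le|I|^s$ for all intervals $I$. Given two such measures $\mu,\nu$ with compact support, define
$$T_\xi:L^2(\mu)\to L^2(\nu),\qquad T_\xi f(y)=\int e(\xi xy)f(x)\,d\mu(x).$$
A bound for the norm of $T_\xi$ at a single large $\xi$ is a fractal uncertainty principle in the sense of Dyatlov and Zahl (\cite{DZ16}). For general Frostman measures with $s\le\frac12$ there is no such bound, so we estimate a mean value in $\xi$ instead. We write $\|\cdot\|_{S^p}$ for the Schatten norm, which dominates the operator norm.

\begin{theorem}\label{sixth}
Let $0<s<1$ and $\epsilon>0$. If $\mu,\nu$ are $s$-Frostman measures on $[0,1]$, then for all $R\ge1$,
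$$\int_R^{2R}\|T_\xi\|_{S^6}^6\,d\xi\le C_{s,\epsilon}R^{1-2s+\epsilon}.$$
\end{theorem}

The exponent is optimal for every $s$. If $\mu=\nu$ is Ahlfors--David regular, testing $T_\xi^*T_\xi$ on intervals of length $c/R$ gives $\|T_\xi\|_{S^6}^6\gtrsim R^{-2s}$ for all $\xi\sim R$. The same test gives $\|T_\xi\|_{S^4}^4\gtrsim R^{-s}$. Two factors would require a fourth moment, so the method stops at $d=3$. We do not settle the pinned conjecture for planar products, nor for sets without product structure.

To state the incidence bound behind Theorem \ref{sixth}, let $\|\lambda\|$ denote the total mass of $\lambda$, and let
$$\ell_\delta(\theta,z)=\{(x,y):0\le x\le1,\ |y-\theta x-z|\le\delta\}.$$

\begin{definition}
A Borel measure $\lambda$ on $[0,1]\times[-1,1]$ is \emph{$s$-admissible} if for all intervals $J,J'$ and all $\theta\in\R$,
$$\lambda\{(x,y):x\in J,\ y-\theta x\in J'\}\le|J|^s|J'|^s.$$
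\end{definition}

A product of two $s$-Frostman measures on $[0,1]$ is $s$-admissible, by Fubini's theorem.

\begin{theorem}\label{inc}
Let $\epsilon>0$ and $0<\delta\le1$.
\begin{itemize}
\item[(a)] Let $0<s\le\frac12$. If $\lambda_1,\lambda_2$ are $s$-admissible and the projections of their supports to the $x$-axis are at distance at least $1/K$, then
$$\int_{-1}^1\!\int_\R\lambda_1(\ell_\delta(\theta,z))^2\,\lambda_2(\ell_\delta(\theta,z))\,dz\,d\theta\le C_{s,\epsilon,K}\,\delta^{2+2s-\epsilon}(\|\lambda_1\|+\|\lambda_2\|).$$
\item[(b)] Let $\frac12\le s<1$, and let $\phi\in C_c^\infty(-1,1)$ have integral zero. If $\lambda$ is $s$-admissible, $|f|\le1$ and
$$F(\theta,z)=\int\delta^{-1}\phi\Big(\frac{z+\theta x-y}\delta\Big)f(x,y)\,d\lambda(x,y),$$
then
$$\int_{-1}^1\!\int_\R|F(\theta,z)|^3\,dz\,d\theta\le C_{s,\epsilon,\phi}\,\delta^{2s-1-\epsilon}\|\lambda\|.$$
\end{itemize}
\end{theorem}

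This is a continuous counterpart of the bound $O(|A|^4\log|A|)$ of Elekes and Ruzsa (\cite{ER03}) for the number of collinear triples in $A\times A$. Roche-Newton (\cite{RN15}) used that bound for the pinned products $(A+a)(A+b)$ of finite sets. The closest results for tubes are the Szemer\'edi--Trotter bounds of Demeter and Wang (\cite{DW}) and the two-ends inequality of Wang and Wu (\cite{WW}), which are closely related to the case $s=\frac12$.

\subsection{Outline of the proofs} There are three steps.

\begin{itemize}
\item For a product measure, the inner integral in \eqref{pinint} splits into one-dimensional factors, each controlled by the norm of some $T_\xi$. H\"older's inequality then reduces Theorems \ref{dist} and \ref{sumprod} to Theorem \ref{sixth}.

\item The function $\xi\mapsto\Tr(T_\xi^*T_\xi)^3$ is the Fourier transform of the distribution of areas of triangles in a Cartesian product. The idea of controlling large values by the trace of a cube is taken from Guth and Maynard (\cite{GM}). An operator version of the broad--narrow argument of Bourgain and Guth (\cite{BG11}) separates the vertices of the triangle and reduces Theorem \ref{sixth} to Theorem \ref{inc}.

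\item To prove Theorem \ref{inc}, we split the set of directions through a typical point into ranges of scales, in the manner of \cite{KS19,OS,WW}. Where the directions are sparse, we iterate the Furstenberg set theorem of Ren and Wang (\cite{RW}). Where they are dense, we use a self-improving inequality if $s\le\frac12$ and orthogonality if $s\ge\frac12$. The Ren--Wang theorem is the only deep result that we use.
\end{itemize}

\section{Proof of Theorems \ref{dist} and \ref{sumprod}}

By Frostman's lemma, $A_j$ carries a non-zero $s_j$-Frostman measure $\mu_j$. Let $N_j(\xi)$ be the operator norm of $T_\xi$ when both measures are $\mu_j$. This is an even function of $\xi$. Translating the measures only multiplies $T_\xi$ by unitary operators, and dilating them rescales $\xi$. Hence Theorem \ref{sixth} gives, for each fixed $c>0$,
\begin{equation}\label{Nj}
\int_{R\le|\xi|\le2R}N_j(c\xi)^6\,d\xi\lesssim R^{1-2s_j+\epsilon},\qquad R\ge1.
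\end{equation}
If $s_j=0$ this is trivial, and if $s_j=1$ we apply the theorem with exponents close to $1$.

Let $\mu=\mu_1\times\dots\times\mu_d$, and let $\kappa_a$ be the image of $\mu$ under $x\mapsto|x-a|^2$. Then $\widehat{\kappa_a}(\xi)=\prod_jm_j(a_j,\xi)$, where
$$m_j(a_j,\xi)=\int e(-\xi(x-a_j)^2)\,d\mu_j(x)=e(-\xi a_j^2)\,T_{2\xi}\big[e(-\xi x^2)\big](a_j).$$
It follows that
\begin{equation}\label{mj}
\int|m_j(a_j,\xi)|^2\,d\mu_j(a_j)\lesssim N_j(2\xi)^2.
\end{equation}
Put $u=\frac23(s_1+s_2+s_3)$. Bound the factors with $j>3$ trivially, and use \eqref{mj}, H\"older's inequality and \eqref{Nj}. This gives
$$\int\!\!\int_{R\le|\xi|\le2R}|\widehat{\kappa_a}(\xi)|^2\,d\xi\,d\mu(a)\lesssim\int_{R\le|\xi|\le2R}\prod_{j=1}^3N_j(2\xi)^2\,d\xi\lesssim R^{1-u+\epsilon}.$$
Summing over dyadic $R$, we see that for $\mu$-almost every $a$,
$$\int_{|\xi|\ge1}|\widehat{\kappa_a}(\xi)|^2|\xi|^{v-1}\,d\xi<\infty\qquad\text{for all }v<u.$$
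Thus the support of $\kappa_a$ has dimension at least $\min\{1,u\}$ (see \cite{Mat15}), and $\kappa_a\in L^2$ if $u>1$. This support is contained in $\{r^2:r\in\Delta_a(E)\}$, which proves (i) and (ii).

For (iii), note that $s_1+\dots+s_6\ge\frac{6s}d>3$. By Cauchy--Schwarz, $\int|m_j|\,d\mu_j\lesssim N_j(2\xi)$. Therefore
$$\int\!\!\int_{R\le|\xi|\le2R}|\widehat{\kappa_a}(\xi)|\,d\xi\,d\mu(a)\lesssim\int_{R\le|\xi|\le2R}\prod_{j=1}^6N_j(2\xi)\,d\xi\lesssim R^{1-\frac13(s_1+\dots+s_6)+\epsilon}.$$
So $\kappa_a$ has a continuous non-zero density for $\mu$-almost every $a$, and its support contains an interval. This completes the proof of Theorem \ref{dist}.

Replacing $(x-a_j)^2$ by $xa_j$ proves all of Theorem \ref{sumprod} except its last sentence. For that, and for later use, define for three points $p_i=(x_i,y_i)$, with indices taken modulo $3$,
$$\det(p)=\sum_{i=1}^3y_i(x_{i+1}-x_{i+2})=(y_1-y_3)(x_2-x_3)+(y_2-y_3)(x_3-x_1).$$
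The operator $U_\xi=T_\xi^*T_\xi$ on $L^2(\mu)$ has kernel $\widehat\nu(\xi(x-x'))$. Hence
\begin{equation}\label{trace}
\|T_\xi\|_{S^6}^6=\Tr U_\xi^3=\int\prod_{i=1}^3\widehat\nu(\xi(x_{i+1}-x_{i+2}))\,d\mu^3=\int e(-\xi\det(p))\,d(\mu\times\nu)^3(p).
\end{equation}
Let $\mu=\nu$ be a non-zero $s$-Frostman measure on $A$ with $\frac12<s<1$. By \eqref{trace} and Theorem \ref{sixth}, the image of $(\mu\times\mu)^3$ under $\det$ has a non-negative integrable Fourier transform. Its density is therefore continuous and positive at $0$. This proves Theorem \ref{sumprod}.

\section{Proof of Theorem \ref{sixth}}

Fix a smooth function $\psi\ge0$, supported in $[\frac12,4]$, with $\psi=1$ on $[1,2]$. We begin with triangles whose vertices are separated.

\begin{lemma}\label{broad}
Let $\mu_1,\mu_2,\mu_3,\nu$ be $s$-Frostman measures on $[0,1]$. Suppose that the $\mu_i$ are supported in three intervals at mutual distance at least $1/K$. Then for $0<\delta\le1$,
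\begin{equation}\label{broadest}
\left|\int\psi(\delta\xi)\int\prod_{i=1}^3\widehat\nu(\xi(x_{i+1}-x_{i+2}))\,d\mu_1\,d\mu_2\,d\mu_3\,d\xi\right|\le C_{s,\epsilon,K}\,\delta^{2s-1-\epsilon}\sum_i\|\mu_i\|.
\end{equation}
\end{lemma}

\begin{proof}
The measures $\lambda_i=\mu_i\times\nu$ are $s$-admissible. By dilating the $y$-variable, we may use Theorem \ref{inc} with slopes $|\theta|\le3K$, at the cost of a constant depending on $K$.

First let $s\le\frac12$. The integral in \eqref{broadest} equals $\int\delta^{-1}\widehat\psi(\det(p)/\delta)\,d\lambda_1d\lambda_2d\lambda_3$. Since $\widehat\psi$ decays rapidly, it suffices to show that
\begin{equation}\label{sublevel}
(\lambda_1\times\lambda_2\times\lambda_3)\{|\det(p)|\le\delta\}\lesssim\delta^{2s-\epsilon}\sum_i\|\lambda_i\|
\end{equation}
for all $\delta>0$. This is trivial for $\delta\gtrsim1$.

If $|\det(p)|\le\delta$, then $p_3$ is within vertical distance $K\delta$ of the line through $p_1$ and $p_2$, and this line has slope at most $K$ in absolute value. So the parameters $(\theta,z)$ with $|\theta|\le3K$ for which $\ell=\ell_{(K+2)\delta}(\theta,z)$ contains all three points have area at least $\delta^2$. The left side of \eqref{sublevel} is therefore at most
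$$\delta^{-2}\int_{|\theta|\le3K}\int\big(\lambda_1(\ell)^2+\lambda_3(\ell)^2\big)\lambda_2(\ell)\,dz\,d\theta,$$
and \eqref{sublevel} follows from Theorem \ref{inc}(a).

Now let $s>\frac12$. Let $\phi$ be the derivative of a non-negative bump function supported in $[-\frac1{100},\frac1{100}]$, so that $\widehat\phi(\eta)\neq0$ for $0<|\eta|\le8$. Write $\phi_\delta=\delta^{-1}\phi(\cdot/\delta)$. For distinct $x_i$, Fourier inversion gives
\begin{equation}\label{lines}
\iint\prod_{i=1}^3\phi_\delta(z+\theta x_i-y_i)\,dz\,d\theta=\int\prod_{i=1}^3\widehat\phi(\delta\xi(x_{i+1}-x_{i+2}))\,e(-\xi\det(p))\,d\xi.
\end{equation}
Indeed, integration in $z$ and $\theta$ restricts the three frequencies to the line $\sum\eta_i=\sum\eta_ix_i=0$. This line is parametrized by $\eta_i=\xi(x_{i+1}-x_{i+2})$, with unit Jacobian.

Let $\chi(x_1,x_2,x_3)$ be a smooth cutoff, equal to $1$ on the product of the three intervals and supported where $\frac1{2K}\le|x_i-x_j|\le2$ for $i\ne j$. The function
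$$w(\eta,x)=\frac{\chi(x)\psi(\zeta)}{\prod_i\widehat\phi(\zeta(x_{i+1}-x_{i+2}))},\qquad\zeta=\frac\eta{x_2-x_3},$$
belongs to $C_c^\infty(\R^4)$. Write $w(\eta,x)=\int\widehat w(\tau,\omega)e(\tau\eta+\omega\cdot x)\,d\tau\,d\omega$ and substitute $\eta=\delta\xi(x_2-x_3)$. By \eqref{lines}, the integral in \eqref{broadest} becomes
$$\int\widehat w(\tau,\omega)\iint F_1(\theta,z+\tau\delta)F_2(\theta,z)F_3(\theta,z)\,dz\,d\theta\;d\tau\,d\omega,$$
where
$$F_i(\theta,z)=\int\phi_\delta(z+\theta x-y)e(\omega_ix)\,d\lambda_i(x,y).$$
The product $F_2F_3$ vanishes unless $|\theta|\le3K$. H\"older's inequality and Theorem \ref{inc}(b) finish the proof.
\end{proof}

We now reduce to the separated case. For $X\subset[0,1]$, let $U^X$ be the compression of $U_\xi$ to $L^2(\mu|_X)$. It is a positive operator with the same non-zero spectrum as $T_\xi1_XT_\xi^*$. Fix a large integer $K$.

Split an interval $J$ into $K$ equal subintervals $J_1,\dots,J_K$. Let $X$ be the union of those with even index and $X'$ the union of those with odd index. Since $T_\xi1_JT_\xi^*=T_\xi1_XT_\xi^*+T_\xi1_{X'}T_\xi^*$, we have
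$$\|U^J\|_{S^3}\le\|U^X\|_{S^3}+\|U^{X'}\|_{S^3}.$$
Write $U^X=N+V$, where $N=\bigoplus_{k\text{ even}}U^{J_k}$ is the block diagonal part. Then $V\ge-N$, so by the min-max principle the negative part of $V$ satisfies $\|V_-\|_{S^3}\le\|N\|_{S^3}$. Consequently
$$\|V\|_{S^3}^3=\Tr V^3+2\|V_-\|_{S^3}^3\le\Tr V^3+2\|N\|_{S^3}^3,$$
and so $\|U^X\|_{S^3}^3\le4\Tr V^3+12\|N\|_{S^3}^3$. Treating $X'$ in the same way, we arrive at
\begin{equation}\label{bn}
\|U^J\|_{S^3}^3\le16B_J(\xi)+48\sum_{k=1}^K\|U^{J_k}\|_{S^3}^3.
\end{equation}
Here $B_J(\xi)$ is the sum of the integrals
$$\int_{J_{k_1}\times J_{k_2}\times J_{k_3}}\prod_{i=1}^3\widehat\nu(\xi(x_{i+1}-x_{i+2}))\,d\mu^3$$
over all triples of distinct indices of equal parity.

Suppose that $|J|=b\ge1/R$. Map $J$ affinely onto $[0,1]$ and multiply the image of $\mu|_J$ by $b^{-s}$. The result is $s$-Frostman and has mass $b^{-s}\mu(J)$. Lemma \ref{broad}, with $\delta=(bR)^{-1}$, gives
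$$\left|\int\psi(\xi/R)B_J(\xi)\,d\xi\right|\lesssim_Kb^{3s-1}(bR)^{1-2s+\epsilon}b^{-s}\mu(J)\le R^{1-2s+\epsilon}\mu(J).$$
If instead $|J|\le1/R$, then $\|U^J\|_{S^3}^3\le(\Tr U^J)^3\le\mu(J)^3\le R^{-2s}\mu(J)$.

Starting from $[0,1]$, iterate \eqref{bn} $n$ times, where $n$ is the least integer with $K^n\ge R$, and integrate against $\psi(\xi/R)$. We obtain
$$\int\psi(\xi/R)\|U_\xi\|_{S^3}^3\,d\xi\lesssim_K48^nR^{1-2s+\epsilon}.$$
If $K^\epsilon\ge48$, then $48^n\le48R^\epsilon$, and Theorem \ref{sixth} follows.

\section{Proof of Theorem \ref{inc}}

Put $t=2s$ and $t_*=\min\{t,2-t\}$. By reflection, it suffices to consider slopes in $[0,1)$. We may take $\delta$ to be dyadic. In (a) this is by monotonicity, and in (b) we absorb a bounded dilation into $\phi$, of which only finitely many derivatives will matter.

We argue along a sequence $\delta\to0$ and pass to subsequences freely. The notation $X\lessapprox Y$ means $X\le\delta^{-o(1)}Y$, uniformly in the points, intervals and cells involved, and $X\approx Y$ means $X\lessapprox Y\lessapprox X$.

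A \emph{flag} is a pair $(p,\theta)$ consisting of a point $p=(x,y)$ and a slope $\theta\in[0,1)$. For dyadic $b,\rho\le1$, a \emph{$(b,\rho)$-cell} is a set of flags of the form
$$\{x\in J,\ \ \theta\in I,\ \ y-\theta_I(x-x_J)\in J'\}.$$
Here $J,I,J'$ are dyadic intervals of lengths $b,\rho,b\rho$, and $x_J,\theta_I$ are the left endpoints of $J,I$. The $(b,\rho)$-cells partition the flags. The points of such a cell form a parallelogram of length $b$ and height $b\rho$. If $\rho'\le\rho$, a $(b,\rho')$-cell meets $O(1)$ of the $(b,\rho)$-cells.

We use the following theorem. In it, a dyadic $\varrho$-tube is the union of the lines $y=\theta x+z$ with $(\theta,z)$ in a dyadic $\varrho$-square, and is identified with that square.

\begin{theorem}[Ren and Wang, {\cite[Theorem 4.1]{RW}}]\label{RW}
For $0<t\le2$, $0<\sigma\le1$ and $\epsilon>0$ there is $\eta>0$ such that the following holds for all small dyadic $\varrho$. Let $\mathcal P$ be a non-empty family of dyadic $\varrho$-squares in $[0,1]^2$. For each $Q\in\mathcal P$, let $\mathcal T(Q)$ be a family of $M$ dyadic $\varrho$-tubes meeting $Q$. Suppose that for every ball $B$ of radius $b\ge\varrho$,
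$$\#(\mathcal P\cap B)\le\varrho^{-\eta}b^t\,\#\mathcal P,\qquad\#(\mathcal T(Q)\cap B)\le\varrho^{-\eta}b^\sigma M.$$
Then $\#\bigcup_Q\mathcal T(Q)\ge M\varrho^{\epsilon-\min\{t,(t+\sigma)/2,1\}}$.
\end{theorem}

We need a version for measures of arbitrarily small mass.

\begin{lemma}\label{RWm}
Fix $0<\sigma\le t_*$ and $c>0$, and let $\varrho\approx\delta^c$ be dyadic. Let $\lambda$ be a measure carried by a set $P\subset[0,1]^2$, with $\lambda(B(p,b))\lessapprox b^t$ for all $p$ and $\varrho\le b\le1$. For $p\in P$, let $\Theta_p\subset\varrho\Z\cap[0,1)$ have $M$ elements, of which $\lessapprox b^\sigma M$ lie in any interval of length $b\ge\varrho$. Then the number $n$ of $(1,\varrho)$-cells that contain a flag $(p,\theta)$ with $p\in P$, $\theta\in\Theta_p$ satisfies
$$n\gtrapprox\|\lambda\|M\varrho^{-(t+\sigma)/2}.$$
\end{lemma}

\begin{proof}
Since $\sigma\le t_*$, the minimum in Theorem \ref{RW} equals $(t+\sigma)/2\le1$. If $0<\|\lambda\|\le\varrho$, the claim follows from $n\ge M$.

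Otherwise let $\lambda^+$ be the sum of $N=\lceil1/\|\lambda\|\rceil$ translates of $\lambda$ by independent uniform vectors in $[0,1]^2$. Each translate gives mass $\lessapprox b^t$ to a dyadic square of side $b\ge\varrho$, and the expected total is $\lesssim N\|\lambda\|b^2\lessapprox b^t$. By Chernoff's inequality and a union bound, we can choose the translates so that $\lambda^+$ gives mass $\lessapprox b^t$ to every such square.

Since $\|\lambda^+\|\ge1$, pigeonholing gives a family $\mathcal P$ of $\varrho$-squares, inside one unit square, that have comparable masses and total mass $\gtrapprox1$. Then $\#(\mathcal P\cap B)\lessapprox b^t\#\mathcal P$ for balls $B$ of radius $b\ge\varrho$. Each $Q\in\mathcal P$ contains a translate of some $p\in P$. Let $\mathcal T(Q)$ consist of $M$ tubes through that translate, one for each slope in $\Theta_p$. A translate of a $(1,\varrho)$-cell accounts for $O(1)$ of these tubes. Hence Theorem \ref{RW} gives $Nn\gtrapprox M\varrho^{-(t+\sigma)/2}$. Finally, $N\lessapprox1/\|\lambda\|$.
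\end{proof}

Suppose that $\lambda$ is a measure and that sets $\Theta_p\subset\delta\Z\cap[0,1)$ depend measurably on $p$. We may shrink these sets and restrict $p$ to a set $P$, losing only a factor $\delta^{o(1)}$ in $\int\#\Theta_p\,d\lambda$, so that they become \emph{uniform}. This means that there is a fixed non-decreasing Lipschitz function $\beta$ on $[0,1]$, with $\beta(0)=0$, such that
$$\#(\Theta_p\cap I)\approx\delta^{\beta(u)-\beta(1)}$$
whenever $p\in P$ and $I$ is a dyadic interval of length $\delta^u\ge\delta$ that meets $\Theta_p$.

The argument is standard (see \cite{KS19,OS}). Pigeonhole the branching numbers at the scales $\delta^{k/N}$, from the finest to the coarsest, at a cost of $(\log1/\delta)^{O(N)}$. Then let $N\to\infty$ slowly and apply the Arzel\`a--Ascoli theorem.

Given uniform sets, let $u_*$ be a point where $\beta(u)-t_*u$ attains its minimum on $[0,1]$. Let $\rho\in[\delta,1]$ be a dyadic number comparable to $\delta^{u_*}$, and put
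$$r=\delta/\rho,\qquad D=\delta^{-\beta(1)},\qquad D_*=\delta^{-\beta(u_*)}.$$
Thus $\Theta_p$ has $\approx D$ elements and meets $\approx D_*$ dyadic intervals of length $\rho$. By the choice of $u_*$,
\begin{equation}\label{dense}
D/D_*\gtrapprox r^{-t_*}.
\end{equation}
Let $\Lambda$ be the measure on flags obtained by choosing $p$ according to $\lambda|_P$ and then $\theta$ uniformly from $\Theta_p$. Its mass is $\lambda(P)$.

\begin{lemma}\label{key}
Suppose in addition that $\lambda$ is $s$-admissible, and fix $\tau>0$. For small $\delta$ there is a set $\cG$ of flags with $\Lambda(\cG)\ge\frac12\lambda(P)$ such that
\begin{align}
\Lambda(\cG\cap C)&\lessapprox\delta^{-\tau}r^t\rho^{t/2}D_*^{-3/2}&&\text{for every $(r,\rho)$-cell $C$},\label{k1}\\
\Lambda(\cG\cap C)&\lessapprox\delta^{-\tau}r^{(t+t_*)/2}\rho^{t/2}D_*^{-1/2}D^{-1}&&\text{for every $(1,\delta)$-cell $C$}.\label{k2}
\end{align}
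\end{lemma}

\begin{proof}
Fix an integer $k\ge1/\tau$, and let $\sigma_j=jt_*/k$ for $0\le j\le k$. Let $u_j$ minimize $\beta(u)-\sigma_ju$, with $u_0=0$ and $u_k=u_*$, and put $u_{k+1}=1$. Comparing the minimizing properties for consecutive indices shows that $u_j\le u_{j+1}$. We also have
\begin{align}
\beta(u)-\beta(u_j)&\ge\sigma_j(u-u_j)&&(u\ge u_j,\ j\le k),\label{lower}\\
\beta(u_{j+1})-\beta(u_j)&\le(\sigma_j+\tau)(u_{j+1}-u_j)&&(j<k).\label{upper}
\end{align}
Choose dyadic numbers $\rho_j\sim\delta^{u_j}$, equal for equal $u_j$, with $\rho_0=1$, $\rho_k=\rho$ and $\rho_{k+1}=\delta$. Put $D_j=\delta^{-\beta(u_j)}$ and
$$G_0=1,\qquad G_{j+1}=G_j(\rho_{j+1}/\rho_j)^{(t+\sigma_j)/2}.$$
By \eqref{upper}, $G_k\lesssim\delta^{-\tau}\rho^{t/2}D_*^{-1/2}$. Also $G_{k+1}=G_kr^{(t+t_*)/2}$. It therefore suffices to construct sets $\cG_1\supset\dots\supset\cG_{k+1}$, each of measure $(1-o(1))\lambda(P)$, such that
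\begin{equation}\label{ind}
\Lambda(\cG_j\cap C)\lessapprox b^tG_j/D_j\qquad\text{for every $(b,\rho_j)$-cell $C$ with }\delta/\rho_j\le b\le1.
\end{equation}

For $j=1$ we take all flags. By admissibility, the parallelogram of a $(b,\rho_1)$-cell has $\lambda$-measure at most $b^t\rho_1^{t/2}=b^tG_1$. A dyadic interval of length $\rho_1$ contains a proportion $\lessapprox1/D_1$ of each $\Theta_p$. This gives \eqref{ind}.

Assume \eqref{ind} for some $1\le j\le k$. We may suppose that $u_{j+1}>u_j$, and we put $\varrho=\rho_{j+1}/\rho_j$. Fix $\epsilon>0$. Call a $(b,\rho_{j+1})$-cell $C'$, with $b\ge\delta/\rho_{j+1}$, \emph{heavy} if
$$\Lambda(\cG_j\cap C')>\delta^{-\epsilon}b^tG_{j+1}/D_{j+1}.$$
We claim that the flags of $\cG_j$ that lie in heavy cells have measure $o(\lambda(P))$. Granting this, we let $\epsilon\to0$ slowly and remove those flags to obtain $\cG_{j+1}$.

If the claim fails, then along a subsequence there is a single dyadic $b$ for which the set $\mathcal F$ of flags of $\cG_j$ in heavy $(b,\rho_{j+1})$-cells has measure $\kappa\lambda(P)$, with $\kappa\approx1$. For a dyadic interval $I$ of length $\rho_j$, call the pair $(p,I)$ \emph{popular} if $\Theta_p\cap I\neq\emptyset$ and $(p,\theta)\in\mathcal F$ for at least a proportion $\kappa/2$ of the $\theta\in\Theta_p\cap I$. Popular pairs account for at least half of the measure of $\mathcal F$.

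For a $(b,\rho_j)$-cell $C$ with slope interval $I$, let $\lambda_C$ be the restriction of $\lambda$ to the points $p$ of its parallelogram for which $(p,I)$ is popular. Then
\begin{equation}\label{sumC}
\sum_C\|\lambda_C\|\gtrapprox D_j\lambda(P).
\end{equation}
Map the parallelogram of $C$ affinely onto $[0,1]^2$, so that $I$ becomes the slope interval $[0,1)$. Under this map, $(1,\varrho)$-cells correspond to $(b,\rho_{j+1})$-cells. We check the hypotheses of Lemma \ref{RWm}.

A ball of radius $b'\in[\varrho,1]$ is covered by the images of $O(1)$ parallelograms of $(bb',\rho_j)$-cells with slope interval $I$, and $bb'\ge\delta/\rho_j$. By popularity and \eqref{ind}, the image of $\lambda_C$ gives this ball mass $\lessapprox(bb')^tG_j$. So we normalize by dividing this measure by $b^tG_j$.

Next, if $(p,I)$ is popular, then the slopes of the flags of $\mathcal F$ at $p$ meet $\gtrapprox D_{j+1}/D_j$ dyadic subintervals of $I$ of length $\rho_{j+1}$. Select the same number $M\approx D_{j+1}/D_j$ of them for every popular pair. By uniformity and \eqref{lower}, after rescaling, $\lessapprox(b')^{\sigma_j}M$ of them lie in any interval of length $b'\ge\varrho$.

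Since $0<\sigma_j\le t_*$, Lemma \ref{RWm} shows that $C$ meets
$$\gtrapprox\frac{\|\lambda_C\|}{b^tG_j}\,M\varrho^{-(t+\sigma_j)/2}\approx\frac{\|\lambda_C\|D_{j+1}}{b^tG_{j+1}D_j}$$
of the $(b,\rho_{j+1})$-cells that contain a flag of $\mathcal F$. All of these are heavy. By \eqref{sumC}, there are $\gtrapprox\lambda(P)D_{j+1}/(b^tG_{j+1})$ heavy $(b,\rho_{j+1})$-cells in total. By the definition of heaviness, there are at most $\delta^\epsilon\lambda(P)D_{j+1}/(b^tG_{j+1})$. This contradiction proves the claim and the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inc}(a)]
Here $t_*=t$. Fix $K$, and write $L=\|\lambda_1\|+\|\lambda_2\|\lesssim1$. Let $\mathcal A(\delta)$ be the supremum, over all pairs $\lambda_1,\lambda_2$ as in the statement, of
$$\delta^{-2-t}L^{-1}\int_0^1\!\int\lambda_1(\ell_\delta(\theta,z))^2\lambda_2(\ell_\delta(\theta,z))\,dz\,d\theta.$$
Trivially $\mathcal A(\delta)\lesssim\delta^{-3}$. Let
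$$\gamma=\limsup_{\delta\to0}\frac{\log\mathcal A(\delta)}{\log(1/\delta)}.$$
We must show that $\gamma\le0$. Suppose that $\gamma>0$, and take a sequence of scales and pairs of measures attaining it.

Bound the integral by $\delta^2$ times the corresponding sum over the tubes $\ell_{3\delta}(\theta,z)$ with $\theta,z\in\delta\Z$. Tubes on which one of the two measures is below $\delta^{10}L$ are negligible. Pigeonholing, we find a family $\cL$ of these tubes and numbers $m_1,m_2$ such that $\lambda_i(\ell)\sim m_i$ for $\ell\in\cL$ and
\begin{equation}\label{a0}
\#\cL\,m_1^2m_2\gtrapprox\delta^{t-\gamma}L.
\end{equation}
For $p$ in the support of $\lambda_1$, let $\Theta_p$ be the set of slopes of the tubes of $\cL$ that contain $p$. Then $\int\#\Theta_p\,d\lambda_1\gtrsim\#\cL\,m_1$. After making these sets uniform, we have
\begin{equation}\label{a1}
D\lambda_1(P)\gtrapprox\#\cL\,m_1.
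\end{equation}
All flags lie in $O(\#\cL)$ of the $(1,\delta)$-cells. So \eqref{k2} gives $\lambda_1(P)\lessapprox\#\cL\,\delta^{-\tau}r^t\rho^{t/2}D_*^{-1/2}D^{-1}$. Together with \eqref{a1}, this yields
\begin{equation}\label{a2}
m_1\lessapprox\delta^{-\tau}r^t\rho^{t/2}D_*^{-1/2}.
\end{equation}

Now let $p=(x,y)\in P$, and let $I$ be one of the $\approx D_*$ dyadic intervals of length $\rho$ that meet $\Theta_p$. There are $\gtrapprox D/D_*$ tubes of $\cL$ through $p$ with distinct slopes in $I$. On the support of $\lambda_2$ they overlap $O(K)$ times. They are all contained in $\ell_{20\rho}(\theta,z)$ whenever $\theta\in I$ and $|y-\theta x-z|\le\rho$. Such a tube therefore contains $p$ and has $\lambda_2$-measure $\gtrapprox m_2D/D_*$. Integrating over $p$, we get
$$\lambda_1(P)D_*\Big(\frac{m_2D}{D_*}\Big)^2\lessapprox\rho^{-2}\int_0^1\!\int\lambda_2(\ell_{20\rho})^2\lambda_1(\ell_{20\rho})\,dz\,d\theta\lessapprox\delta^{-\gamma}\rho^tL.$$
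The last step is the definition of $\gamma$, used at the scale $20\rho\ge\delta$ with the two measures interchanged. It is trivial if $\rho\gtrsim1$.

Since $\lambda_1(P)\le L$, it follows that $\lambda_1(P)Dm_2D_*^{-1/2}\lessapprox\delta^{-\gamma/2}\rho^{t/2}L$. Combining this with \eqref{a1} and \eqref{a2}, and recalling that $r\rho=\delta$, we obtain
$$\#\cL\,m_1^2m_2\lessapprox\lambda_1(P)Dm_1m_2\lessapprox\delta^{t-\tau-\gamma/2}L.$$
For $\tau<\gamma/2$ this contradicts \eqref{a0}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{inc}(b)]
Here $t_*=2-t$. It suffices to prove that, along any sequence of scales and data and for any fixed $\tau>0$, the integral is $\lessapprox\delta^{t-1-\tau}\|\lambda\|$ on a subsequence.

In each dyadic $\delta$-square of the $(\theta,z)$-plane, choose a point where $|F|$ is at least half its supremum on that square. We have $|F|\lesssim\delta^{-1}\|\lambda\|$, and values below $\delta^{10}\|\lambda\|$ are negligible. So we may assume that there are a set $\cL$ of the chosen points and a number $m$ such that $|F|\sim m$ on $\cL$ and
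\begin{equation}\label{b0}
\int_0^1\!\int|F|^3\,dz\,d\theta\lessapprox\delta^2\#\cL\,m^3.
\end{equation}
Choose unimodular coefficients $c_{\theta,z}$ with $c_{\theta,z}F(\theta,z)=|F(\theta,z)|$ on $\cL$. For a dyadic interval $I\subset[0,1)$ of length at least $\delta$, let $\cL_I=\{(\theta,z)\in\cL:\theta\in I\}$ and
$$h_I(x,y)=\sum_{(\theta,z)\in\cL_I}c_{\theta,z}\,\phi\Big(\frac{z+\theta x-y}\delta\Big),\qquad a_I=|h_I|+1_{\bigcup_{\cL_I}\ell_\delta(\theta,z)}.$$
Then
\begin{equation}\label{b1}
\delta m\,\#\cL\lesssim\int a_{[0,1)}\,d\lambda.
\end{equation}

\emph{Orthogonality.} We claim that if $|I|=\rho$ and $r=\delta/\rho$, then
\begin{equation}\label{orth}
\sum_\Pi\sup_\Pi a_I^2\lesssim\frac{\#\cL_I}r,
\end{equation}
where $\Pi$ runs over the parallelograms of the $(r,\rho)$-cells with slope interval $I$ and $0\le x\le1$. Each tube of $\cL_I$ meets $O(1/r)$ of these parallelograms, which accounts for the indicator function.

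To treat $h_I$, fix a smooth cutoff $\chi\ge1_{[0,1]}$. The inner product in $L^2(\chi(x)\,dx\,dy)$ of the functions $\phi((z+\theta x-y)/\delta)$ attached to $(\theta,z)$ and $(\theta',z')$ is
$$\delta\int\chi(x)\,\Phi\Big(\frac{z-z'+(\theta-\theta')x}\delta\Big)dx,$$
where $\Phi$ is the autocorrelation of $\phi$. This vanishes unless $|z-z'|\lesssim\delta+|\theta-\theta'|$. Since $\int\phi=0$, the function $\Phi$ is the second derivative of a compactly supported function. Two integrations by parts bound the inner product by $C\delta(1+|\theta-\theta'|/\delta)^{-3}$. Schur's test now gives
$$\int_0^1\!\int|h_I|^2\,dy\,dx\lesssim\delta\,\#\cL_I.$$
Let $\partial_1=r(\partial_x+\theta_I\partial_y)$ and $\partial_2=\delta\partial_y$. The functions $\partial_1h_I$, $\partial_2h_I$ and $\partial_1\partial_2h_I$ have the same form as $h_I$, with bounded coefficients and with a derivative of $\phi$ in place of $\phi$. So they obey the same bound. The Sobolev inequality on each $\Pi$, which has area $r\delta$, gives \eqref{orth}.

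\emph{Selection of directions.} Fix $p$ with $a_{[0,1)}(p)>0$. The numbers $a_I=a_I(p)$ have three properties. Each is either $0$ or at least $1$. They are $O(1)$ when $|I|=\delta$. Finally, $a_I\le a_{I'}+a_{I''}$, where $I',I''$ are the two halves of $I$.

Give $[0,1)$ the mass $a_{[0,1)}$. Down to length $\delta$, divide the mass of each interval between its halves in the ratio $a_{I'}:a_{I''}$. The resulting measure $\omega$ satisfies $\omega(I)\le a_I$ for all $I$. Let $\Theta_p$ consist of the left endpoints of those $\delta$-intervals in which the distribution function of $\omega$ first reaches one of the values $1,2,3,\dots$. Then
\begin{equation}\label{b2}
\#\Theta_p\gtrsim a_{[0,1)}(p),\qquad\#(\Theta_p\cap I)\le\omega(I)+1\le2a_I(p)\quad\text{if }I\cap\Theta_p\ne\emptyset.
\end{equation}
Make these sets uniform, which preserves the second inequality. By \eqref{b1} and the first inequality,
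\begin{equation}\label{b3}
\delta m\,\#\cL\lessapprox D\lambda(P).
\end{equation}

\emph{Conclusion.} Let $\rho$, $r$, $D_*$ and $\cG$ be as in Lemma \ref{key}. Suppose that $p\in P$ and $\theta\in\Theta_p$, and let $I$ be the dyadic interval of length $\rho$ containing $\theta$. Then $a_I(p)\gtrapprox D/D_*$ by \eqref{b2}. Integrate the square of this inequality over $\cG$, and use \eqref{k1} and \eqref{orth}. We get
$$(D/D_*)^2\lambda(P)\lessapprox\delta^{-\tau}r^{t-1}\rho^{t/2}D_*^{-3/2}\,\#\cL.$$
By \eqref{dense}, $(D/D_*)^{-1/2}\lessapprox r^{1-t/2}$. Hence
$$D^{3/2}\lambda(P)\lessapprox\delta^{-\tau}(D/D_*)^{-1/2}r^{t-1}\rho^{t/2}\,\#\cL\lessapprox\delta^{t/2-\tau}\,\#\cL.$$
Together with \eqref{b3}, this gives
$$(\delta m\,\#\cL)^3\lessapprox\big(D^{3/2}\lambda(P)\big)^2\lambda(P)\lessapprox\delta^{t-2\tau}(\#\cL)^2\|\lambda\|.$$
In other words, $\delta^2\#\cL\,m^3\lessapprox\delta^{t-1-2\tau}\|\lambda\|$. Since $\tau$ is arbitrary, the theorem follows from \eqref{b0}.
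\end{proof}

\begin{thebibliography}{99}

\bibitem{BG11} J. Bourgain and L. Guth, \emph{Bounds on oscillatory integral operators based on multilinear estimates}, Geom. Funct. Anal. \textbf{21} (2011), 1239--1295.

\bibitem{BIY} W. Burstein, A. Iosevich and A. Yavicoli, \emph{Falconer's conjecture through descent and chaining}, arXiv:2611.14867.

\bibitem{DW} C. Demeter and H. Wang, \emph{Szemer\'edi--Trotter bounds for tubes and applications}, arXiv:2406.06884.

\bibitem{DORZ} X. Du, Y. Ou, K. Ren and R. Zhang, \emph{New improvement to Falconer distance set problem in higher dimensions}, arXiv:2309.04103.

\bibitem{DZ16} S. Dyatlov and J. Zahl, \emph{Spectral gaps, additive energy, and a fractal uncertainty principle}, Geom. Funct. Anal. \textbf{26} (2016), 1011--1094.

\bibitem{ER03} G. Elekes and I. Z. Ruzsa, \emph{Few sums, many products}, Studia Sci. Math. Hungar. \textbf{40} (2003), 301--308.

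\bibitem{EHI} M. B. Erdo\u gan, D. Hart and A. Iosevich, \emph{Multiparameter projection theorems with applications to sums-products and finite point configurations in the Euclidean setting}, in Recent Advances in Harmonic Analysis and Applications, Springer, 2013, 93--103.

\bibitem{Fal85} K. J. Falconer, \emph{On the Hausdorff dimensions of distance sets}, Mathematika \textbf{32} (1985), 206--212.

\bibitem{GLW} S. Gan, B. Liu and S. Wu, \emph{Lebesgue measure of distance sets and $L^2$ ball inflation}, arXiv:2610.05015.

\bibitem{GIOW} L. Guth, A. Iosevich, Y. Ou and H. Wang, \emph{On Falconer's distance set problem in the plane}, Invent. Math. \textbf{219} (2020), 779--830.

\bibitem{GM} L. Guth and J. Maynard, \emph{New large value estimates for Dirichlet polynomials}, arXiv:2405.20552.

\bibitem{ILLLR} K. Inami, J. Li, Y. Liang, B. Liu and F. Romero Acosta, \emph{On the proof of Falconer distance conjecture}, arXiv:2611.13789.

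\bibitem{IL} A. Iosevich and B. Liu, \emph{Falconer distance problem, additive energy and Cartesian products}, Ann. Acad. Sci. Fenn. Math. \textbf{41} (2016), 579--585.

\bibitem{KS19} T. Keleti and P. Shmerkin, \emph{New bounds on the dimensions of planar distance sets}, Geom. Funct. Anal. \textbf{29} (2019), 1886--1948.

\bibitem{Liu19} B. Liu, \emph{An $L^2$-identity and pinned distance problem}, Geom. Funct. Anal. \textbf{29} (2019), 283--294.

\bibitem{Mat87} P. Mattila, \emph{Spherical averages of Fourier transforms of measures with finite energy; dimensions of intersections and distance sets}, Mathematika \textbf{34} (1987), 207--228.

\bibitem{Mat15} P. Mattila, \emph{Fourier Analysis and Hausdorff Dimension}, Cambridge University Press, 2015.

\bibitem{OAI} OpenAI, \emph{The Falconer distance conjecture in all dimensions}, preprint, September 2026, github.com/openai/math.

\bibitem{OS} T. Orponen and P. Shmerkin, \emph{Projections, Furstenberg sets, and the $ABC$ sum-product problem}, arXiv:2301.10199.

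\bibitem{RW} K. Ren and H. Wang, \emph{Furstenberg sets estimate in the plane}, arXiv:2308.08819.

\bibitem{RN15} O. Roche-Newton, \emph{A short proof of a near-optimal cardinality estimate for the product of a sum set}, 31st International Symposium on Computational Geometry (2015), 74--80.

\bibitem{WW} H. Wang and S. Wu, \emph{Restriction estimates using decoupling theorems and two-ends Furstenberg inequalities}, arXiv:2411.08871.

\end{thebibliography}

\end{document}
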